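\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\logl}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}

\begin{document}

\title{Bounded Gaps between Primes and Products of Three Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a prime and a product of exactly three primes lie within a bounded distance of each other infinitely often. The same holds for products of $r$ primes and products of $s$ primes whenever $r,s\ge2$ have the same parity. In each case a bounded interval can be found with any given number of integers of both kinds.
\end{abstract}

\maketitle

2020 Mathematics Subject Classification: 11N05, 11N25, 11N36

\section{Introduction}

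Let $E_r$ be the set of products of exactly $r$ distinct primes, so that $E_1$ is the set of primes. Each of these sets has bounded gaps infinitely often. This is due to Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY} for $r=2$, to Thorne \cite{Th} for $r\ge3$ and to Zhang \cite{Zh} for $r=1$. Maynard \cite{May} and, independently, Tao found any given number of primes in a bounded interval.

Much less is known about the distance between $E_r$ and $E_s$ for $r\ne s$. The papers above show that several members of a family of linear forms take values of the required kind. They give no control over which members do so, and hence do not produce one value of each of two kinds. Chen's theorem \cite{Chen} and the work of Sono \cite{Sono} allow either one or two prime factors. Recent preprints have broken the parity barrier for shifted primes \cite{OAI,LWW}, and Hughes \cite[Theorem 12]{Hu} obtains $p+2\in E_s$ infinitely often for some fixed but unspecified $s$. These preprints are not used here. We know of no earlier result for the pairs $(r,s)=(1,3)$ or $(2,4)$.

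We shall prove that, for an absolute constant $C$, the inequality
\[ |p-p_1p_2p_3|\le C \]
has infinitely many solutions in distinct primes $p,p_1,p_2,p_3$. This is a case of Theorem~\ref{mixed}, which also covers all $r,s\ge2$ of equal parity. Theorem~\ref{exceptions} compares the primes with the other sets $E_s$.

The idea is as follows. We find a large $x$ with a prime near $x$, an element of $E_1\cup E_2$ near $x/2$, and another near $x/6$. If the second of these numbers is in $E_2$, or the third is prime, then multiplying it by $2$ or $6$ gives an element of $E_3$ near $x$. Otherwise the second is prime, and three times the third is an element of $E_3$ near it.

The existence of $x$ comes from a sieve result (Theorem~\ref{blocks}), which in turn needs an estimate for remainder terms (Theorem~\ref{remainder}). Dividing a tuple into blocks and taking second moments with Maynard's weights is a device of Banks, Freiberg and Maynard \cite{BFM}. We combine it with the approach of Mikawa \cite{Mik} and Matom\"aki \cite{Mat} to almost primes in almost all short intervals. In particular, our use of Richert's weights \cite{Ri} at level $5/9$ after a preliminary sieve follows \cite[\S2]{Mat}, where it is also remarked that Weil's bound should be enough. Adjoining fixed prime factors to values of linear forms goes back to Heath-Brown \cite{HB}; see also \cite{GGPY2}.

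Our notation is as follows. The letter $p$ denotes a prime, $N$ is large, $\logl=\log N$, and $o(1)$ refers to $N\to\infty$ with all other parameters fixed. We put $e(x)=\exp(2\pi ix)$ and $P(z)=\prod_{p<z}p$. The function $\psi(m,z)$ equals $1$ if $(m,P(z))=1$ and $0$ otherwise. We write $\tau$, $\tau_k$ for the divisor functions and $\gamma$ for Euler's constant. A small absolute constant $\eps\in(0,1/200]$ is fixed in Lemma~\ref{minorant}. We also fix a smooth function $\Phi\ge0$, supported on $[1,2]$, with $\int\Phi=1$. Integral linear forms $L_i(n)=a_in+b_i$ ($1\le i\le k$) are called \emph{admissible} if $a_i\ge1$, $a_ib_j\ne a_jb_i$ for $i\ne j$, and no prime divides $L_1(n)\cdots L_k(n)$ for every $n$.

\begin{theorem}\label{blocks}
For each $J\ge1$ there is a constant $C_1(J)$ with the following property. Let $t\ge1$ and $K\ge\exp(C_1(J)t)$, and let $JK$ admissible forms be divided into $J$ blocks of $K$ forms. Then for every large $N$ there is an $n\in[N,2N]$ such that
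\begin{enumerate}
\item[(i)] at least $t$ forms of the first block are prime at $n$;
\item[(ii)] in every block, at least $t$ forms take values at $n$ that lie in $E_1\cup E_2$ and have no prime factor below $N^{1/8}$.
\end{enumerate}
\end{theorem}

The next two theorems are our main results.

\begin{theorem}\label{mixed}
Suppose that $(r,s)=(1,3)$, or that $2\le r<s$ and $r\equiv s\pmod2$. There is a constant $C_2=C_2(s)$ such that, for $t\ge1$ and $N>N_0(s,t)$, some subinterval of $[N,C_2N]$ of length at most $\exp(C_2t)$ contains $t$ elements of $E_r$ and $t$ elements of $E_s$.
\end{theorem}

Call a pair $(r,s)$ \emph{linked} if for every $t$ there is an $H$ such that, for arbitrarily large $x$, the interval $[x,x+H]$ contains $t$ elements of $E_r$ and $t$ elements of $E_s$.

\begin{theorem}\label{exceptions}
There is a prime $\ell$ such that $(1,s)$ is linked for every $s\not\equiv2\pmod\ell$. Moreover, either we may take $\ell=2$, or every pair $(r,s)$ with $2\le r<s$ is linked.
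\end{theorem}

One expects every pair to be linked. We do not prove this for any specified pair of opposite parity, such as $(1,2)$. Theorem~\ref{blocks} allows the numbers near $x,x/2,x/6,\dots$ to lie alternately in $E_1$ and $E_2$, and this is how the parity obstruction appears here. Among pairs of equal parity, only $(1,s)$ with odd $s\ge5$ remain undecided, and Theorem~\ref{exceptions} confines any failures among them to one residue class.

To state the remainder estimate, call a natural number $d$ \emph{flexible} if
\begin{equation}\label{flex}
d=uv\quad\text{for some natural numbers } u,v \text{ with}\quad v\le N^{1/9},\quad u^2v\le N^{1-\eps}.
\end{equation}
A flexible number is at most $N^{5/9}$.

\begin{theorem}\label{remainder}
Let $L_i(n)=a_in+b_i$ $(i=1,2)$, where $a_i\ge1$ and $a_2b_1\ne a_1b_2$. Let $Q\le N^{\eps/10}$ be divisible by every prime factor of $a_1a_2$, and let $\nu$ be an integer. If $\alpha_1,\alpha_2$ are supported on flexible numbers and $|\alpha_i(d)|\le2$, then
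\[
\sum_{\substack{(d_1,d_2)=1\\(d_1d_2,Q)=1}}\alpha_1(d_1)\alpha_2(d_2)
\Biggl(\sum_{\substack{n\equiv\nu\bmod Q\\ d_1\mid L_1(n),\ d_2\mid L_2(n)}}\Phi\Bigl(\frac nN\Bigr)-\frac{N}{Qd_1d_2}\Biggr)\ll N^{1-\eps/3}.
\]
The implied constant depends only on $L_1$, $L_2$, $\Phi$ and $\eps$.
\end{theorem}

\section{Reduction of Theorem~\ref{blocks} to Two Propositions}

In this section implied constants are absolute unless a subscript shows otherwise. We begin with two standard sieve lemmas. In both, $g$ is any multiplicative function with $0\le g(p)<1$, and $V(z)=\prod_{p<z}(1-g(p))$.

\begin{lemma}\label{fund}
For $2\le z\le D$ there are real numbers $\rho_d^\pm$, with $|\rho_d^\pm|\le1$ and supported on $d\le D$, $d\mid P(z)$, such that
\[ \sum_{d\mid m}\rho_d^-\le\psi(m,z)\le\sum_{d\mid m}\rho_d^+ \qquad(m\ge1). \]
For every $g$ satisfying $V(w)/V(w')\le C\log w'/\log w$ $(2\le w<w')$, we have
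\[ \sum_d\rho_d^\pm g(d)=\bigl(1+O_C(e^{-\log D/\log z})\bigr)V(z). \]
\end{lemma}

\begin{proof}
See \cite[Lemma 6.3]{IK}.
\end{proof}

Suppose that $z^2\le D$. Put $\lambda_d^+(D,z)=\mu(d)$ if $d=p_1\cdots p_l$ with $z>p_1>\dots>p_l$ and $p_1\cdots p_{j-1}p_j^3<D$ for all odd $j\le l$. Put $\lambda_d^+(D,z)=0$ for other $d$. Define $\lambda_d^-(D,z)$ in the same way with even $j$.

\begin{lemma}\label{linear}
Let $\zeta=\log D/\log z\in[2,4]$.
\begin{enumerate}
\item[(i)] We have $\sum_{d\mid m}\lambda_d^-\le\psi(m,z)\le\sum_{d\mid m}\lambda_d^+$ for all $m\ge1$.
\item[(ii)] If $V(w)/V(w')\le(1+C/\log w)\log w'/\log w$ for $2\le w<w'$, then
\[ \sum_d\lambda_d^+g(d)\le\Bigl(\frac{2e^\gamma}{\min(\zeta,3)}+O_C\bigl((\log D)^{-1/6}\bigr)\Bigr)V(z), \]
and, when $\zeta=4$,
\[ \sum_d\lambda_d^-g(d)\ge\Bigl(\frac{e^\gamma\log3}{2}+O_C\bigl((\log D)^{-1/6}\bigr)\Bigr)V(z). \]
\item[(iii)] If $D=D'D''$ with $D',D''\ge1$, then every $d$ with $\lambda_d^\pm\ne0$ can be written as $d'd''$ with $d'\le D'$ and $d''\le D''$.
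\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are the linear sieve \cite[\S12.1]{FI}. Part (iii) is an observation of Iwaniec \cite{Iw}. The support conditions and $z^2\le D$ give $p_1\cdots p_{j-1}p_j^2<D$ for every $j$. So if $p_1\cdots p_{j-1}=d'd''$ with $d'\le D'$ and $d''\le D''$, then $d'p_j\le D'$ or $d''p_j\le D''$. Now use induction on $j$.
\end{proof}

From here until the end of Section 3, $L_1,\dots,L_k$ are the forms of Theorem~\ref{blocks}, with $k=JK$. Let $\eta\in(0,\eps/20]$ be a constant to be chosen in terms of $J$, and put
\[ \delta=\eta/2,\qquad\kappa=e^{-\eps/\eta},\qquad z_0=N^\eta,\qquad R=N^\delta, \]
\[ D_0=\log\log\logl,\qquad W=\prod_{p\le D_0}p,\qquad B=\frac{\varphi(W)}{W}\log R,\qquad\sigma=\frac{W}{\varphi(W)\logl}. \]
Thus $B\sigma=\delta$. We take $N$ so large that $D_0$ exceeds $4k^2$, every $a_i$ and every $|a_ib_j-a_jb_i|$. Define multiplicative functions $f$ and $g$, supported on squarefree numbers coprime to $W$, by
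\[ f(p)=\frac1{p-k},\qquad g(p)=\frac1{p-k+1}\qquad(p>D_0). \]
Since $g(p)\le p^{-1}+p^{-3/2}$, this $g$ satisfies the hypotheses of Lemmas \ref{fund} and \ref{linear} with an absolute constant $C$. So does its restriction to any set of primes. By Mertens' theorem,
\begin{equation}\label{mertens}
V(x)=(1+o(1))\,e^{-\gamma}\sigma\logl/\log x\qquad(x\ge z_0).
\end{equation}
From now on $\rho^\pm_d$ are the weights of Lemma~\ref{fund} with $z=z_0$ and $D=N^\eps$.

We next construct a minorant for $E_1\cup E_2$. Put
\[ T_q=N^{-3\eps}\min\bigl(N^{5/9}q^{-1},\,Nq^{-2}\bigr),\qquad z=T_1^{1/4},\qquad y=N^{1/2-2\eps}, \]
and, for $z\le p<y$,
\[ z_p=\min\bigl(z,T_p^{1/2}\bigr),\qquad\varpi_p=\frac1{1-11\eps}\Bigl(1-\frac{\log p}{\log y}\Bigr). \]
Then $z>N^{1/8}$, and for these $p$ we have $T_p\ge N^\eps$, $z_p>z_0$ and $z_p^2\le T_p\le z_p^3$. For $(d,P(z_0))=1$ let
\[ c_1(d)=\lambda_d^+(T_1,z),\qquad
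c_2(d)=\lambda_d^+(T_1,z)-\lambda_d^-(T_1,z)+\sum_{\substack{pd'=d\\ z\le p<y}}\varpi_p\lambda_{d'}^+(T_p,z_p), \]
and let $c_1(d)=c_2(d)=0$ for other $d$. These coefficients are supported on squarefree numbers and have absolute value at most $2$. For $l=1,2$ define
\[ \vartheta_l(m)=\sum_{d\mid m}c_l(d),\qquad\varrho_l(m)=\psi(m,z_0)\vartheta_l(m),\qquad\beta_l=\frac{V(z_0)}{\sigma}\sum_dc_l(d)g(d). \]

\begin{lemma}\label{minorant}
If $\eps$ is a sufficiently small absolute constant, the following hold for large $N$.
\begin{enumerate}
\item[(i)] We have $\vartheta_l\ge0$, and $\varrho_l(m)\le2^{1+2/\eta}$ for $m\le N^{1+\eps}$. Also $\varrho_1(p)=1$ for $p\ge z$.
\item[(ii)] Let $1<m\le N^{1+\eps}$, with $p^2\nmid m$ for all $p\ge z$. Then $\varrho_1(m)-\varrho_2(m)\le1$. This difference can be positive only if $m\in E_1\cup E_2$ and $\psi(m,z)=1$.
\item[(iii)] We have $0\le\beta_2\le\beta_1-1/20$ and $\beta_1\le5$.
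\item[(iv)] If $\rho_{d_0}^\pm c_l(d)\ne0$, then $d_0d$ is flexible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma~\ref{linear}(i), applied to the part of $m$ composed of primes $\ge z_0$, gives $\vartheta_l\ge0$. If $\psi(m,z_0)=1$ and $m\le N^{1+\eps}$, then $m$ has at most $2^{2/\eta}$ divisors. The last assertion is immediate.

(ii) Lemma~\ref{linear}(i) and $\psi(m,z_p)\ge\psi(m,z)$ give
\[ \varrho_1(m)-\varrho_2(m)\le\psi(m,z)\Bigl(1-\sum_{p\mid m,\ z\le p<y}\varpi_p\Bigr). \]
Suppose that $\psi(m,z)=1$, so that $m$ is squarefree. If $m$ has at least three prime factors, then
\[ (1-11\eps)\sum_{p\mid m,\ p<y}\varpi_p\ge\sum_{p\mid m}\Bigl(1-\frac{\log p}{\log y}\Bigr)\ge3-\frac{1+\eps}{1/2-2\eps}\ge1-11\eps. \]

(iii) Apply Lemma~\ref{linear}(ii) with $g$ restricted to the primes $\ge z_0$, and use \eqref{mertens}. We obtain $\beta_1\le2\logl/(3\log z)+o(1)\le5$ and
\[ \frac{\beta_1-\beta_2}{2}\ge\frac{\logl\log3}{\log T_1}-\sum_{z\le p<y}\frac{\varpi_p\logl}{p\log T_p}+o(1). \]
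By the prime number theorem, the sum over $p$ tends to
\[ \frac1{1-11\eps}\int_{5/36-3\eps/4}^{1/2-2\eps}\frac{1-x/(1/2-2\eps)}{\min(5/9-x,\,1-2x)-3\eps}\,\frac{dx}{x}. \]
The integrand is bounded uniformly in $\eps$. Hence, as $\eps\to0$, the limiting lower bound for $(\beta_1-\beta_2)/2$ tends to
\begin{multline*}
\frac95\log3-\int_{5/36}^{4/9}\frac{1-2x}{x(5/9-x)}\,dx-\int_{4/9}^{1/2}\frac{dx}x\\
=\frac95\log\frac{15}{16}+\frac15\log\frac{15}4-\log\frac98>0.03.
\end{multline*}
So $\beta_1-\beta_2\ge1/20$ for small $\eps$. Finally $\beta_2\ge0$, because $\sum_dc_2(d)g(d)$ is the mean of $\vartheta_2(m)$ when each prime $p\le N$ divides $m$ independently with probability $g(p)$.

(iv) We have $d=qd'$, where $q$ is $1$ or a prime in $[z,y)$, and $d'$ is in the support of a linear sieve of level $T_q$. Let $Y=\min(T_q,N^{1/9})$. By Lemma~\ref{linear}(iii), $d'=u'v$ with $u'\le T_q/Y$ and $v\le Y$. With $u=d_0qu'$ we get
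\[ u^2v\le N^{2\eps}q^2T_q^2/Y=N^{2\eps}\max\bigl(q^2T_q,\,(qT_q)^2N^{-1/9}\bigr)\le N^{1-\eps}.\qedhere \]
\end{proof}

For a symmetric function $F$ on $[0,1]^k$ and $j=0,1,2$, write
\[ I_j=\int\Bigl(\int F(x_1,\dots,x_k)\,dx_1\cdots dx_j\Bigr)^2dx_{j+1}\cdots dx_k, \]
so that $I_0=\int F^2$. The function in the next lemma has the shape used in \cite[\S7]{May}.

\begin{lemma}\label{Flemma}
Let $k\ge3$. There is a symmetric Riemann integrable $F:[0,1]^k\to[0,1]$, vanishing when $x_1+\dots+x_k>1$, for which $I_0,I_1,I_2$ are positive and
\[ I_0I_2\le(1+O(\kappa))I_1^2,\qquad\frac{I_1}{I_0}\gg\frac{\kappa\log k}{k}. \]
\end{lemma}

\begin{proof}
Define $A>3k$ by $A/\log A=3k/\kappa$. Let $G(x)=(1+Ax)^{-1}$ on $[0,1/4]$ and $G(x)=0$ elsewhere. Take $F=\prod G(x_i)$ when $\sum x_i\le1$, and $F=0$ otherwise. We have
\[ G_1:=\int G=\frac{\log(1+A/4)}A,\qquad G_2:=\int G^2=\frac1{A+4},\qquad\int xG(x)^2dx\le\frac{G_1}A. \]
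Clearly $0<I_j\le G_1^{2j}G_2^{k-j}$.

Let $x_2,\dots,x_k$ be independent random variables with density $G^2/G_2$. Each has mean at most $2(\log A)/A$. By Markov's inequality, their sum exceeds $3/4$ with probability at most $\kappa$. Hence $I_1\ge(1-\kappa)G_1^2G_2^{k-1}$. This gives the first inequality, and also $I_1/I_0\gg(\log A)^2/A\gg\kappa(\log k)/k$.
\end{proof}

We now define Maynard's weights, written in an orthogonal basis. For $p>D_0$ put
\[ \xi_p(m)=\begin{cases}-1&\text{if }p\mid m,\\ f(p)&\text{if }p\nmid m,\end{cases} \]
and let $\xi_r=\prod_{p\mid r}\xi_p$. With $F$ as in Lemma~\ref{Flemma}, set
\[ \Lambda(m_1,\dots,m_k)=\sum_{r_1,\dots,r_k}F\Bigl(\frac{\log r_1}{\log R},\dots,\frac{\log r_k}{\log R}\Bigr)\prod_{i=1}^k\xi_{r_i}(m_i). \]
Here each $r_i\le R$ is squarefree and coprime to $W$; the $r_i$ need not be coprime to each other.

We have $\xi_p(m)=f(p)-(1+f(p))1_{p\mid m}$ and $\prod_{p\le R}(1+f(p))\ll\logl$. Expanding the products therefore gives
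\begin{equation}\label{expand}
\Lambda(m_1,\dots,m_k)=\sum_{\substack{d_i\mid m_i\ (1\le i\le k)\\ d_1\cdots d_k\le R}}\lambda_{\mathbf d},\qquad
\lambda_{\mathbf d}\ll_k\logl^{2k},\qquad\sum_{\mathbf d}|\lambda_{\mathbf d}|\ll_kR\logl^{3k},
\end{equation}
where each $d_i$ is squarefree and coprime to $W$.

By admissibility, there is a $\nu_0$ with $(L_i(\nu_0),W)=1$ for all $i$. Let
\[ w_n=\Phi(n/N)\,\Lambda(L_1(n),\dots,L_k(n))^2\quad\text{if }n\equiv\nu_0\pmod W, \]
and $w_n=0$ otherwise. For a function $X$ of $n$, write $\langle X\rangle=\sum w_nX(n)/\sum w_n$.

\begin{proposition}\label{first}
We have $\sum_nw_n=(1+o(1))NB^kI_0/W$. For $1\le i\le k$, $l=1,2$ and large $N$,
\[ \langle1_{E_1}(L_i(n))\rangle=(1+o(1))\frac{\delta I_1}{I_0},\qquad
\langle\varrho_l(L_i(n))\rangle=(\beta_l+O(\kappa))\frac{\delta I_1}{I_0}. \]
\end{proposition}

\begin{proposition}\label{second}
For $i\ne j$, $l=1,2$ and large $N$,
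\[ \langle\varrho_l(L_i(n))\varrho_l(L_j(n))\rangle\le(\beta_l^2+O(\kappa))\frac{\delta^2I_2}{I_0}. \]
\end{proposition}

The propositions are proved in Section 3. We first show how they are used.

\begin{proof}[Proof of Theorem~\ref{blocks}]
Choose $n$ at random with probability proportional to $w_n$. Put $M=K\delta I_1/I_0$. Lemma~\ref{Flemma} gives $M\gg\delta\kappa J^{-1}\log K$. Once $\eta$ has been fixed in terms of $J$, a suitable $C_1(J)$ therefore ensures that
\[ M\ge\max\bigl(40t,\ 2^{1+2/\eta}\kappa^{-1}\bigr). \]

For a given block, let $Y_l=\sum\varrho_l(L_i(n))$, summed over the forms in that block. Proposition~\ref{first} gives $\langle Y_l\rangle=(\beta_l+O(\kappa))M$. In $\langle Y_l^2\rangle$, we bound the diagonal terms by Lemma~\ref{minorant}(i), and the others by Proposition~\ref{second} and Lemma~\ref{Flemma}. This yields
\begin{equation}\label{Ysq}
\langle Y_l^2\rangle\le2^{1+2/\eta}\langle Y_l\rangle+(\beta_l^2+O(\kappa))M^2=(\beta_l^2+O(\kappa))M^2.
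\end{equation}
Thus $\langle(Y_l-\beta_lM)^2\rangle\ll\kappa M^2$. By Chebyshev's inequality, outside an event of probability $O(J\kappa)$ we have $|Y_l-\beta_lM|\le M/100$ for both values of $l$ and every block. Lemma~\ref{minorant}(iii) then gives
\[ Y_1-Y_2\ge M/40\ge t\quad\text{in every block.} \]

There are $O_k(N/z)$ integers $n\in[N,2N]$ for which some $L_i(n)$ is divisible by the square of a prime $\ge z$. Since $w_n\ll_kR^2\logl^{6k}$, they have total probability $o(1)$. By Lemma~\ref{minorant}(ii), conclusion (ii) of the theorem fails with probability $O(J\kappa)$. We fix $\eta$ so small that this probability is below $1/200$ and that \eqref{Ysq} gives $\langle Y_1^2\rangle\le26M^2$.

Let $X$ be the number of forms in the first block that are prime at $n$. Then $X\le Y_1$ and $\langle X\rangle=(1+o(1))M$. By Cauchy's inequality, the event $X\ge M/2$ has probability at least
\[ \frac{(\langle X\rangle-M/2)^2}{\langle X^2\rangle}\ge\frac1{104}+o(1)>\frac1{200}. \]
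So some $n\in[N,2N]$ satisfies both (i) and (ii).
\end{proof}

\section{Proof of Propositions \ref{first} and \ref{second}}

In this section implied constants may depend on $\eta$ and on the forms, except that those in $O(\kappa)$ are absolute.

We compare the values $L_i(n)$ with a random model. Let $m_1,\dots,m_k$ be random squarefree numbers composed of primes in $(D_0,N]$, where the events $p\mid m_i$ are independent and have probability $g(p)$. Let $\mathcal C$ be the event that the $m_j$ are pairwise coprime. Let $\mathcal C_i$ be the event that the $m_j$ with $j\ne i$ are pairwise coprime.

Distinct primes remain independent after conditioning on either event. Since $g(p)/(1-g(p))=1/(p-k)$, a prime $p$ divides a given $m_j$ with probability $1/p$ on $\mathcal C$. On $\mathcal C_i$ this probability is $1/(p-1)$ for $j\ne i$. Hence, for squarefree $d_j\le N$,
\begin{equation}\label{model}
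\Pb(d_j\mid m_j\text{ for all }j\mid\mathcal C)=\prod_j\frac1{d_j},\qquad
\Pb(d_j\mid m_j\text{ for all }j\ne i\mid\mathcal C_i)=\prod_{j\ne i}\frac1{\varphi(d_j)},
\end{equation}
provided that $W$ and the $d_j$ involved are pairwise coprime. Otherwise the probability is zero. Correspondingly, the conditions $n\equiv\nu_0\pmod W$ and $d_j\mid L_j(n)$ define one residue class modulo $W\prod d_j$ in the first case, and have no solution in the second.

For $S\subset\{1,\dots,k\}$, let $\Lambda_S$ be obtained from $\Lambda$ by replacing $m_i$ with $1$ for each $i\in S$. Then $\Lambda=\Lambda_S$ whenever the $m_i$ with $i\in S$ have no prime factor $\le R$.

\begin{lemma}\label{orth}
Let $|S|\le2$. Then
\[ \Ex\Lambda_S^2=(1+o(1))B^{k+|S|}I_{|S|}. \]
If $D_0<p\le N$ and $S'$ is a set of at most two indices outside $S$, then
\[ \Ex(\Lambda_S^2\mid p\text{ divides }m_j\text{ for all }j\in S')\ll B^{k+|S|}. \]
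\end{lemma}

\begin{proof}
A direct calculation gives $\Ex\xi_p(m_j)=0$ and $\Ex\xi_p(m_j)^2=f(p)$. The products $\prod_{j\notin S}\xi_{r_j}(m_j)$ are therefore orthogonal, with mean squares $\prod_{j\notin S}f(r_j)$. Since $\xi_r(1)=f(r)$,
\[ \Ex\Lambda_S^2=\sum_{(r_j)_{j\notin S}}\ \prod_{j\notin S}f(r_j)\Biggl(\sum_{(r_i)_{i\in S}}F\Bigl(\frac{\log r_1}{\log R},\dots,\frac{\log r_k}{\log R}\Bigr)\prod_{i\in S}f(r_i)\Biggr)^2. \]
We use the standard estimate
\[ \sum_{r\le R^x}f(r)=(x+o(1))B\qquad(0<x\le1), \]
which is \cite[Lemma 6.1]{May} with $\gamma(p)=pg(p)$. It says that the measure with mass $f(r)/B$ at each point $\log r/\log R$, $r\le R$, converges weakly to Lebesgue measure on $[0,1]$. As $F$ is Riemann integrable, the first assertion follows on expanding the square.

On the event in the second assertion, $\xi_{pr}(m_j)=-\xi_r(m_j)$ for $j\in S'$ and $p\nmid r$. So $\Lambda_S$ is a linear combination of those products in which $p\nmid r_j$ for all $j\in S'$, with coefficients $O(B^{|S|})$. The conditioning does not affect these products. Orthogonality now gives the bound $O(B^{2|S|}B^{k-|S|})$.
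\end{proof}

Fix $l\in\{1,2\}$ and put
\[ \theta^\pm(m)=\sum_{d\mid m}\rho_d^\pm,\qquad U^\pm(m)=\theta^\pm(m)\vartheta_l(m)=\sum_{d\mid m}\alpha^\pm(d), \]
where $\alpha^\pm$ is the Dirichlet convolution of $\rho^\pm$ and $c_l$. By Lemma~\ref{minorant}, we have $U^-\le\varrho_l\le U^+$. Moreover $|\alpha^\pm|\le2$, and $\alpha^\pm$ is supported on squarefree flexible numbers.

\begin{lemma}\label{decouple}
For $|S|\le2$ and either choice of sign,
\[ \Ex\Bigl(\Lambda_S^2\prod_{i\in S}U^\pm(m_i)\Bigm|\mathcal C\Bigr)=B^k\Bigl(\bigl((\beta_l+O(\kappa))\delta\bigr)^{|S|}I_{|S|}+o(1)\Bigr). \]
Also $\Ex(\Lambda_{\{i\}}^2\mid\mathcal C_i)=(1+o(1))B^{k+1}I_1$.
\end{lemma}

\begin{proof}
The factors $\theta^\pm(m_i)$ and $\vartheta_l(m_i)$ depend on disjoint sets of primes, so they are independent. Lemma~\ref{fund} gives
\begin{equation}\label{Umean}
\Ex U^\pm(m_i)=(\beta_l+O(\kappa))\sigma.
\end{equation}
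We claim that, uniformly for $D_0<p\le N$,
\begin{equation}\label{Ubound}
\Ex|U^\pm(m_i)|\ll\sigma,\qquad\Ex\bigl(|U^\pm(m_i)|\bigm|p\text{ divides }m_i\bigr)\ll\sigma.
\end{equation}
With or without the conditioning, the mean of $\vartheta_l(m_i)$ is at most $4\prod_{z_0\le p'\le N}(1+g(p'))\ll1$. Next,
\[ |\theta^+(m)|=\theta^+(m),\qquad|\theta^-(m)|\le2\psi(m,z_0)-\theta^-(m). \]
So Lemma~\ref{fund} gives $\Ex|\theta^\pm(m_i)|\ll V(z_0)\ll\sigma$. The same bound holds if the single value $g(p)$ is changed to $1/2$, since this at most doubles the constant $C$ in that lemma. The mean after this change is at least half of the mean conditional on $p\mid m_i$. This proves \eqref{Ubound}.

The complement of $\mathcal C$ is the union of the events $p\mid(m_j,m_{j'})$ with $p>D_0$ and $j<j'$. Their probabilities add up to $O(1/D_0)$. Conditionally on any one of them, the $m_i$ are still independent. By Lemma~\ref{orth} and \eqref{Ubound}, the conditional mean of $\Lambda_S^2\prod_{i\in S}|U^\pm(m_i)|$ is therefore $O(B^{k+|S|}\sigma^{|S|})=O(B^k)$. Hence
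\[ \Ex\Bigl(\Lambda_S^2\prod_{i\in S}U^\pm(m_i)\Bigm|\mathcal C\Bigr)=\Ex\Lambda_S^2\prod_{i\in S}\Ex U^\pm(m_i)+O(B^k/D_0). \]
Lemma~\ref{orth} and \eqref{Umean} give the first assertion. The same argument shows that $\Ex(\Lambda_{\{i\}}^2\mid\mathcal C_i)=\Ex\Lambda_{\{i\}}^2+O(B^{k+1}/D_0)$, which gives the second.
\end{proof}

Below, $\sum^*$ denotes a sum over $n\equiv\nu_0\pmod W$ with weight $\Phi(n/N)$, in which $\Lambda_S$ is evaluated at $(L_1(n),\dots,L_k(n))$.

\begin{proof}[Proof of Proposition~\ref{first}]
The sum of $\Phi(n/N)$ over a residue class modulo $q$ is $N/q+O(1)$. By \eqref{expand} and \eqref{model}, for $|S|\le1$ we have
\[ \sideset{}{^*}\sum\Lambda_S^2\prod_{i\in S}U^\pm(L_i(n))=\frac NW\,\Ex\Bigl(\Lambda_S^2\prod_{i\in S}U^\pm(m_i)\Bigm|\mathcal C\Bigr)+O(R^2\logl^{6k}N^{5/9}). \]
With $S$ empty, Lemma~\ref{decouple} gives the formula for $\sum w_n$. Since $R<z_0$, we have $\Lambda=\Lambda_{\{i\}}$ whenever $\varrho_l(L_i(n))\ne0$. Therefore
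\[ \sideset{}{^*}\sum\Lambda_{\{i\}}^2U^-(L_i(n))\le\sum_nw_n\varrho_l(L_i(n))\le\sideset{}{^*}\sum\Lambda_{\{i\}}^2U^+(L_i(n)), \]
and Lemma~\ref{decouple} gives the formula for $\langle\varrho_l(L_i(n))\rangle$.

We may also replace $\Lambda$ by $\Lambda_{\{i\}}$ when $L_i(n)$ is prime. After expanding $\Lambda_{\{i\}}^2$, each term with compatible congruences restricts $n$ to a class $\nu$ modulo
\[ Q=W\prod_{j\ne i}[d_j,d_j']\le WR^2. \]
Then $L_i(n)$ runs over the class $L_i(\nu)$ modulo $a_iQ$. This class is reduced, because no prime above $D_0$ divides the values of two different forms at $\nu$. Every prime factor of $a_i$ divides $W$, so $\varphi(a_iQ)=a_i\varphi(Q)$. The expected weighted number of prime values is thus $N'/\varphi(Q)$, where
\[ N'=\int\frac{\Phi(x/N)}{\log L_i(x)}\,dx=(1+o(1))\frac N\logl. \]

Each $Q$ occurs at most $\tau_{3k}(Q)$ times, with coefficients $O(\logl^{4k})$. Partial summation, Cauchy's inequality and the Bombieri--Vinogradov theorem bound the total error by $O_A(N\logl^{-A})$ for every $A$, as in \cite[(5.20)]{May}. By \eqref{model} and Lemma~\ref{decouple}, the main terms add up to
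\[ \frac{N'}{\varphi(W)}\Ex(\Lambda_{\{i\}}^2\mid\mathcal C_i)=(1+o(1))\frac NWB^k\delta I_1.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{second}]
Let $S=\{i,j\}$. As before,
\[ \sum_nw_n\varrho_l(L_i(n))\varrho_l(L_j(n))\le\sideset{}{^*}\sum\Lambda_S^2\,U^+(L_i(n))U^+(L_j(n)). \]
Expand $\Lambda_S^2$. Each term with compatible congruences restricts $n$ to a class modulo some $Q$ with $W\mid Q$ and $Q\le WR^2\le N^{\eps/10}$. For $n$ in this class, the numbers $Q$, $L_i(n)$ and $L_j(n)$ are pairwise coprime. So we may expand both factors $U^+$ and apply Theorem~\ref{remainder} with $\alpha_1=\alpha_2=\alpha^+$. By \eqref{expand} and \eqref{model}, the right-hand side above equals
\[ \frac NW\,\Ex\bigl(\Lambda_S^2\,U^+(m_i)U^+(m_j)\bigm|\mathcal C\bigr)+O(R^2\logl^{6k}N^{1-\eps/3}). \]
Now apply Lemma~\ref{decouple} and divide by $\sum w_n$.
\end{proof}

\section{Proof of Theorem~\ref{remainder}}

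This section does not depend on Sections 2 and 3. In a fraction, a bar denotes the inverse modulo the denominator. We write $d\sim D$ for $D\le d<2D$.

\begin{lemma}\label{weil}
If $b$ is an integer, $c\ge1$ and $D\ll c$, then
\[ \sum_{\substack{d\sim D\\(d,c)=1}}e\Bigl(\frac{b\overline d}{c}\Bigr)\ll\tau(c)(b,c)^{1/2}c^{1/2}\log2c. \]
\end{lemma}

\begin{proof}
Complete the sum and use Weil's bound $|S(a,b;c)|\le\tau(c)(a,b,c)^{1/2}c^{1/2}$ for Kloosterman sums \cite[Corollary 11.12]{IK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{remainder}]
Split the sum into $O(\logl^2)$ ranges $d_1\sim D_1$, $d_2\sim D_2$. The hypotheses are symmetric in the two forms, so we may suppose that $D_1\le D_2$. For each flexible $d_2$ fix one factorization $d_2=uv$ as in \eqref{flex}, and split further into ranges $u\sim U$, $v\sim V$. In a nonempty range,
\begin{equation}\label{ranges}
D_1\le D_2\asymp UV,\qquad V\le N^{1/9},\qquad U^2V\le N^{1-\eps}.
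\end{equation}
It is enough to show that each range contributes $O(N^{1-2\eps/5+o(1)})$.

Put $Q'=a_1Q$, $A=a_2Q'$ and $\Delta=a_2b_1-a_1b_2$. Write $L_1(n)=d_1m$, so that $a_1L_2(n)=a_2d_1m-\Delta$. The conditions on $n$ are equivalent to
\[ d_1m\equiv L_1(\nu)\pmod{Q'},\qquad a_2d_1m\equiv\Delta\pmod{d_2}. \]
Since $A$, $d_1$ and $d_2$ are pairwise coprime, these define one class modulo $Q'd_2$. By Poisson summation, the sum over $n$ equals
\[ \frac1{Q'd_2}\sum_{h\in\mathbb Z}e\Bigl(\frac{hL_1(\nu)\overline{d_1d_2}}{Q'}+\frac{h\Delta\overline{Ad_1}}{d_2}\Bigr)\int\Phi\Bigl(\frac{d_1x-b_1}{a_1N}\Bigr)e\Bigl(-\frac{hx}{Q'd_2}\Bigr)dx. \]
The term $h=0$ is $N/(Qd_1d_2)$. Repeated integration by parts shows that the terms with
\[ |h|>H:=QD_1D_2N^{\eps/10-1} \]
contribute $O(1)$ in total. We may therefore assume that $H\ge1$.

The integrand vanishes unless $0<x\ll N/D_1$. Fix $x$ and the class of $d_1$ modulo $Q'$. Apart from $e(h\Delta\overline{Ad_1}/d_2)$, every factor now depends either on $d_1$ alone or on $(d_2,h)$ alone. The number of classes is offset by the factor $1/Q'$. So the terms with $0<|h|\le H$ contribute $O(N(D_1D_2)^{-1}\sup|T|)$, where
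\[ T=\sum_{d\sim D_1}\alpha(d)\sum_{\substack{u\sim U,\ v\sim V\\(uv,Ad)=1}}\ \sum_{0<|h|\le H}\beta(u,v,h)\,e\Bigl(\frac{h\Delta\overline{Ad}}{uv}\Bigr) \]
and the supremum is over coefficients with $|\alpha|,|\beta|\le1$.

Cauchy's inequality in $d$ and $u$ gives
\[ |T|^2\ll D_1U\sum_{\substack{u\sim U,\ v,v'\sim V\\(uvv',A)=1}}\ \sum_{0<|h|,|h'|\le H}\Biggl|\sum_{\substack{d\sim D_1\\(d,uvv')=1}}e\Bigl(\frac{\Delta(hv'-h'v)\overline{Ad}}{uvv'}\Bigr)\Biggr|. \]
Write $b=hv'-h'v$. By the divisor bound, at most $HVN^{o(1)}$ quadruples $(v,v',h,h')$ have $b=0$. For these we bound the inner sum by $O(D_1)$.

For $b\ne0$ we use Lemma~\ref{weil}, which applies because $uvv'\gg D_1$. We have
\[ (b,uvv')\le(b,u)(hv',v)(h'v,v')\le(b,u)(h,v)(h',v')(v,v')^2. \]
Use the inequality $\sum_{n\le X}(n,q)\le X\tau(q)$ to sum first over $u$, then over $h$ and $h'$, and finally over $v$ and $v'$. This shows that the sum of $(b,uvv')^{1/2}$ over all terms with $b\ne0$ is at most $UV^2H^2N^{o(1)}$. Altogether,
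\[ |T|^2\ll N^{o(1)}D_1U\bigl(UHVD_1+UV^2H^2(UV^2)^{1/2}\bigr), \]
that is,
\[ \Bigl(\frac{|T|}{D_1D_2}\Bigr)^2\ll N^{o(1)}\Bigl(\frac HV+\frac{H^2U^{1/2}V}{D_1}\Bigr). \]
Since $H\le D_1D_2N^{\eps/5-1}$, the inequalities \eqref{ranges} give
\[ \frac HV\ll N^{\eps/5-1}U^2V\le N^{-4\eps/5} \]
and
\[ \frac{H^2U^{1/2}V}{D_1}\ll N^{2\eps/5-2}(U^2V)^{7/4}V^{9/4}\le N^{2\eps/5-7\eps/4}\le N^{-4\eps/5}. \]
Hence $T\ll D_1D_2N^{-2\eps/5+o(1)}$, as required.
\end{proof}

\section{Proof of Theorems \ref{mixed} and \ref{exceptions}}

Both theorems rest on the following consequence of Theorem~\ref{blocks}.

\begin{lemma}\label{chain}
For each $J\ge1$ there is a constant $C_3=C_3(J)$ with the following property. For $t\ge1$ and $N>N_0(J,t)$, there are numbers $\omega_0,\dots,\omega_J\in\{1,2\}$ with $\omega_0=1$, and intervals $\mathcal I_0,\dots,\mathcal I_J\subset[N,C_3N]$ of length at most $\exp(C_3t)$, such that
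\begin{equation}\label{star}
\mathcal I_i\text{ contains }t\text{ elements of }E_{\omega_j+j-i}\qquad(0\le i\le j\le J).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the product of the first $j$ primes, with $\Pi_0=1$. Put $K=\lceil\exp(2tC_1(J+1))\rceil$, and let $\mathcal H$ consist of the first $K$ primes above $K'=\max(\Pi_J,(J+1)K)$. For $0\le j\le J$, take as block $j$ the forms
\[ L_{j,h}(n)=\frac{\Pi_J}{\Pi_j}\,n+h\qquad(h\in\mathcal H). \]
No two of these forms are proportional. A prime $p\le K'$ divides none of their values at $n=0$. Modulo a prime $p>K'$ they have at most $(J+1)K<p$ roots in all. So the forms are admissible.

Apply Theorem~\ref{blocks} with $2t$ in place of $t$, taking block $0$ as the first block. For the resulting $n$ and each $j$, there is an $\omega_j\in\{1,2\}$ such that $t$ of the numbers $L_{j,h}(n)$ lie in $E_{\omega_j}$ and are coprime to $\Pi_J$. We may take $\omega_0=1$. For $i\le j$, multiplying these numbers by $\Pi_j/\Pi_i$ gives $t$ distinct elements of $E_{\omega_j+j-i}$ in
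\[ \mathcal I_i=\Bigl[\frac{\Pi_J}{\Pi_i}\,n,\ \frac{\Pi_J}{\Pi_i}\,n+\Pi_J\max\mathcal H\Bigr]. \]
The lemma follows, since $\max\mathcal H\ll_JK\log K$.
\end{proof}

In the setting of Lemma~\ref{chain}, say that $\mathcal I_i$ \emph{realizes} $(r,s)$ if it contains $t$ elements of $E_r$ and $t$ elements of $E_s$. Let
\[ \mathcal Z=\{0\le j<J:\ \omega_j=1,\ \omega_{j+1}=2\}. \]
This set contains no two consecutive integers. If $a\ge2$ and $i+a-1\le J$, then \eqref{star} with $j=i+a-2$ and $j=i+a-1$ shows that
\begin{equation}\label{unless}
\mathcal I_i\text{ contains }t\text{ elements of }E_a\text{ unless }i+a-2\in\mathcal Z.
\end{equation}

\begin{lemma}\label{alternate}
Let $2\le r<s$ and $1\le q\le J-s+1$. Suppose that none of $\mathcal I_0,\dots,\mathcal I_q$ realizes $(r,s)$. Then for every integer $j\in[r-2,r-2+q]$, at least one of $j$ and $j+s-r$ lies in $\mathcal Z$. Of any two consecutive integers in this range, exactly one lies in $\mathcal Z$.
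\end{lemma}

\begin{proof}
The first assertion follows from \eqref{unless} with $i=j-r+2$. If neither $j$ nor $j+1$ were in $\mathcal Z$, then $\mathcal Z$ would contain the consecutive integers $j+s-r$ and $j+s-r+1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixed}]
For $(r,s)=(1,3)$, take $J=2$ in Lemma~\ref{chain}. If $\omega_1=2$ or $\omega_2=1$, then $\mathcal I_0$ realizes $(1,3)$ by \eqref{star}. Otherwise $\omega_1=1$ and $\omega_2=2$, and $\mathcal I_1$ realizes $(1,3)$.

Now let $2\le r<s$ with $s-r$ even, and take $J=2s$. Suppose that no $\mathcal I_i$ realizes $(r,s)$, and apply Lemma~\ref{alternate} with $q=s-r$. At least one of $r-2$ and $s-2$ lies in $\mathcal Z$. Membership of $\mathcal Z$ alternates between these two numbers, and their difference is even, so both lie in $\mathcal Z$. Then neither $r-1$ nor $s-1$ lies in $\mathcal Z$. This contradicts the first assertion of Lemma~\ref{alternate} at $j=r-1$.
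\end{proof}

\begin{proof}[Proof of Theorem~\ref{exceptions}]
Suppose we are given finitely many pairs that are not linked. If $t$ is large enough, then for each fixed $J$ and all large $N$, no interval $\mathcal I_i$ in Lemma~\ref{chain} realizes any of them. If one of the pairs is $(1,s)$ with $s\ge3$, then \eqref{star} and \eqref{unless} give
\begin{equation}\label{propagate}
\omega_i=1\quad\Longrightarrow\quad\omega_{i+s-2}=1\ \text{ and }\ \omega_{i+s-1}=2\qquad(i+s-1\le J).
\end{equation}

The pair $(1,1)$ is linked, since $\omega_0=1$. Let $\mathcal S$ be the set of $s\ge3$ for which $(1,s)$ is not linked. For the first assertion we must show that some prime divides $s-2$ for every $s\in\mathcal S$.

If not, there are $s_1,\dots,s_m\in\mathcal S$ such that $s_1-2,\dots,s_m-2$ have greatest common divisor $1$. Every large integer is a sum of these numbers, with repetitions allowed. Choose $u$ so that both $u$ and $u+s_1-1$ are such sums, and take $J=u+s_1$. Starting from $\omega_0=1$, repeated use of \eqref{propagate} gives $\omega_u=\omega_{u+s_1-1}=1$. But \eqref{propagate} with $i=u$ and $s=s_1$ gives $\omega_{u+s_1-1}=2$, a contradiction.

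For the second assertion, suppose that $\mathcal S$ contains an odd number $s_0$, and that some pair $(r,s)$ with $2\le r<s$ is not linked. Take $q=(r+1)s_0$ and $J=q+s$. By \eqref{propagate}, both $r(s_0-2)$ and $(r+1)(s_0-2)$ lie in $\mathcal Z$. These numbers belong to $[r-2,r-2+q]$ and their difference is odd. This contradicts Lemma~\ref{alternate}.
\end{proof}

\end{document}
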